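\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,tikz-cd,hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathscr{V}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ov}{\overline}
\newcommand{\pf}{\mathrm{pf}}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\val}{val}
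\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\numberwithin{thm}{subsection}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{setup}[thm]{Setup}

\title[Uniform bounds for jumps of N\'eron--Severi groups]
{Uniform bounds for jumps of N\'eron--Severi groups in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By theorems of Christensen and Ambrosi, a smooth proper family over an
algebraically closed field of characteristic $p$ other than $\ov\F_p$ has a
closed fiber at which the Picard number does not jump. We prove that along a
curve, jumps of expected codimension at least two are finite in number, with a
bound that is uniform in the curve. Precisely, fix a smooth projective family
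with almost simple monodromy group. On a curve of bounded degree with full
monodromy, either the local system comes from a curve over $\ov\F_p$, or the
number of atypical points is bounded. No condition is placed on the Newton
polygon. For $p$ odd and $e\geq5$ prime to $p$, it follows that a generically
ordinary Lefschetz pencil of surfaces of degree $e$ in $\PP^3$, whose image in
moduli is not defined over $\ov\F_p$, has at most $N(e,p)$ smooth members of
Picard number greater than one. The proof relies on the local monodromy theorem
of D'Addezio and van Hoften.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k=\ov\F_p$. Throughout, $K$ stands for an algebraically closed field
containing $k$, and $\rho(X)$ for the rank of the N\'eron--Severi group of a
smooth projective $K$-variety $X$. We begin with the most concrete case of our
results.

\begin{thm}\label{thm:pencil}
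Let $p$ be odd and let $e\geq5$ be prime to $p$. There is an integer
$N=N(e,p)$ with the following property. Consider a Lefschetz pencil of surfaces
of degree $e$ in $\PP^3_K$, for any $K$. Suppose that some smooth member is
ordinary, and that the closure of the image of the pencil in the coarse moduli
space is not defined over $k$. Then at most $N$ smooth members $X$ have
$\rho(X)>1$.
\end{thm}

A general surface of degree $e$ is ordinary \cite{Ill}, so such pencils exist
as soon as $K\neq k$.

In characteristic $0$, the existence of a closed fiber with the generic Picard
number is due to Andr\'e \cite{And} and to Maulik and Poonen \cite{MP}. For
$K\neq k$ it was proved by Ambrosi \cite{Amb} and by Christensen \cite{Chr}.
Christensen also showed that the jumping locus is $t$-adically nowhere dense
among the integral points of a suitable open set. Much more is expected. A new
divisor class on a surface imposes $p_g$ conditions, so for $p_g\geq 2$ a curve
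with large monodromy should meet the jumping locus in a finite set. In
characteristic $0$ this expectation goes back to de Jong, and it is a case of
the Zilber--Pink conjecture (see \cite{BKU2}). Its geometric part, which
includes curves not defined over $\ov\Q$, is treated by Pila and Scanlon
\cite{PS}, Baldi, Klingler and Ullmo \cite{BKU1}, and Klingler and Tayou
\cite{KT}.

In characteristic $p$, the closest work known to us is \cite{Green}, which
contains finiteness statements of this type for curves in products of modular
curves. Jiang \cite{Jia} and Lam and Shankar \cite{LS} study other unlikely
intersection problems in Shimura varieties. Jiang, Shankar and Yang \cite{JSY}
study jumps for K3 surfaces, where $p_g=1$. Our main theorem is a uniform
Zilber--Pink theorem for curves. It applies to cohomology of any degree, with
any Newton polygon.

\begin{setup}\label{set:main}
Let $S\subseteq\PP^n_k$ be a smooth locally closed subvariety and $X\to S$ a
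smooth projective morphism. Fix $i\geq0$ and a prime $\ell\neq p$. Let $\V$ be
the $\Q_\ell$-local system, and $\E$ the $F$-isocrystal, formed by the $H^i$ of
the fibers.

For a variety $Z$ over $k$ or $K$ with a map to $S$, let $G(Z)$ be the identity
component of the Zariski closure of the monodromy of $\V$ on the smooth locus of
$Z$. Put $G=G(S)$. If $Z$ is a smooth $k$-variety, the Lie algebra of the
corresponding crystalline monodromy group is an $F$-isocrystal $\fg_Z$ on $Z$
(see Section \ref{sec:mono}). Put
\[
  d(Z)=\sum_{-1\leq\lambda<0}|\lambda|,
\]
where $\lambda$ runs through the generic slopes of $\fg_Z$, with multiplicity.
This is an integer.

For $s\in S(K)$, let $Z_s$ be the smooth locus of the smallest closed
$k$-subvariety of $S$ containing $s$. Put $G_s=G(Z_s)$ and $d(s)=d(Z_s)$. For a
$K$-curve $C\to S$, let $d(C)$ be the value of $d$ at a geometric generic point
of $C$. We call $s\in C(K)$ \emph{atypical} if
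\[
  d(s)\leq d(C)-2 .
\]
We say that $C$ \emph{comes from $k$} if there are a $k$-curve $C_0$, a local
system $\mathscr W$ on $C_0$, and dominant maps of $K$-curves
$C\leftarrow C'\to C_{0,K}$ such that $\V$ and $\mathscr W$ have isomorphic
pullbacks to $C'$.
\end{setup}

For a Newton stratum with full monodromy in a Shimura variety, $d$ is the
dimension of the central leaves. So $d(C)-d(s)$ should be regarded as the number
of conditions needed to cut the monodromy down to $G_s$.

\begin{thm}\label{thm:main}
In Setup \ref{set:main}, suppose that $G$ is almost simple over $\ov\Q_\ell$.
For every $m$ there is an integer $N$ such that the following holds for all $K$.
If $C\subseteq S_K$ is a curve of degree at most $m$ with $G(C)=G$, and $C$ does
not come from $k$, then $C$ has at most $N$ atypical points.
\end{thm}

The last hypothesis is necessary when $d(C)\geq2$, since a curve with $G(C)=G$
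which comes from $k$ has infinitely many points with $G_s=1$
(Lemma \ref{lem:constant}). Our proof does not give a value for $N$.

\begin{cor}\label{cor:NS}
In Setup \ref{set:main}, let $i=2$. Suppose that $G=\SO(V)$, where $V$ is the
orthogonal complement of the $G$-invariants for the form given by a relatively
ample class, and that $\dim V\geq5$. For a curve $C$ put
$\delta(C)=\sum_{\lambda<1}(1-\lambda)$, the sum being over the generic slopes
on $C$ of the summand of $\E$ corresponding to $V$. Let $\ov\eta$ be a geometric
generic point of $S$.

For every $m$ there is an $N$ such that, for every curve $C$ as in
Theorem \ref{thm:main} with $\delta(C)\geq2$,
\[
  \#\{s\in C(K):\rho(X_s)>\rho(X_{\ov\eta})\}\leq N .
\]
\end{cor}

For ordinary surfaces in $\PP^3$ we have $\delta=p_g$.

\begin{cor}\label{cor:AV}
Let $g\geq3$. Let $S$ be a component of a fine moduli space of principally
polarized abelian varieties of dimension $g$ over $k$, with level prime to $p$,
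and take $i=1$. For every $m$ there is an $N$ with the following property. Let
$C\subseteq S_K$ be a closed curve of degree at most $m$ which meets the
ordinary locus, has $G(C)=\Sp_{2g}$, and is not defined over $k$. Then
$G_s=\Sp_{2g}$, and in particular $\End(X_s)=\Z$, for all but at most $N$ points
$s\in C(K)$.
\end{cor}

All of these results are deduced in Section \ref{sec:red} from the next theorem,
which makes no assumption on $G$.

\begin{thm}\label{thm:key}
In Setup \ref{set:main}, let $Y\to B$ be a family of curves in the sense of
Section \ref{sec:not}, with a map $Y\to S$. Suppose that the geometric generic
fiber of $Y\to B$ has monodromy group $G(Y)$. Suppose also that for every dense
open $B^\circ\subseteq B$, the number of atypical points of $Y_b$ is unbounded
as $K$ and $b\in B^\circ(K)\setminus B(k)$ vary. Then there is a commutative
diagram of dominant maps of smooth $k$-varieties
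\[
\begin{tikzcd}
Y\arrow[d]&Y'\arrow[l]\arrow[r]\arrow[d]&T\arrow[d]\\
B&B'\arrow[l]\arrow[r]&B''
\end{tikzcd}
\]
with the following properties.
\begin{enumerate}[(a)]
\item The maps $Y'\to Y$, $B'\to B$ and $Y'\to T\times_{B''}B'$ are
quasi-finite.
\item $\dim T=\dim B''+1$ and $\dim B''<\dim B$.
\item The map $Y'\to T$ is smooth and surjective with geometrically connected
fibers. The connected monodromy group of its geometric generic fiber is a proper
normal subgroup of $G(Y)$.
\end{enumerate}
\end{thm}

Theorem \ref{thm:key} is proved in Section \ref{sec:key}. An ultraproduct of
atypical points gives a formal arc through the generic point of $Y$, along which
crystalline parallel transport stays in a subgroup of codimension at least two.
We show that this subgroup may be taken to be normal. The Taylor coefficients of
parallel transport in the direction of the fibers then give algebraic functions
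which are constant along the arc. These functions define $T$.

Several ingredients have precedents. The passage to a limit in a compact
$p$-adic parameter space follows the use of $\NS\otimes\Z_p$ in \cite{MP} and
\cite{Chr}. Differentiating along the base field to obtain uniform bounds is the
method of Buium and Voloch \cite{BV}. Our parallel transport is a form of the
generalized Serre--Tate coordinates of Caraiani--Scholze, Chai--Oort and
D'Addezio--van Hoften (see \cite{DvH}). The comparison of contraction rates in
Section \ref{sec:normal} is inspired by Chai's rigidity theorem \cite{Cha}. The
search for algebraic first integrals is inspired by the differential approach to
Ax--Schanuel theorems \cite{BCFN}.

\subsection{A counterexample for non-simple monodromy}

Graphs of Frobenius show that Theorem \ref{thm:main} fails for products. Let
$U\subseteq\mathbb A^1_k$ carry a family defined over $\F_q$, with almost simple
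monodromy group $G_0$ and with $d(U)\geq2$. A generically ordinary Lefschetz
pencil of quintic surfaces will do if $p$ is odd. On $S=U\times U$ take the
disjoint union of the two pullbacks, so that $G=G_0\times G_0$.

Let $K=\ov{k(t)}$ and let $C$ be the curve $y=x+t$. It is the geometric generic
fiber of $y-x$, so $G(C)$ is normal in $G$. It also surjects onto both factors.
Hence $G(C)=G$ and $d(C)=2d(U)$.

For each $j\geq1$ there is a point $s\in C(K)$ with $x+t=x^{q^j}$. Then $Z_s$ is
the graph of a power of Frobenius, so $G_s\cong G_0$ and $d(s)=d(U)$. Thus $C$
has infinitely many atypical points. It does not come from $k$, by
Lemma \ref{lem:constant}.

\section{Notation and conventions}\label{sec:not}

Varieties and curves are integral. A \emph{family of curves} is a smooth
surjective morphism of smooth $k$-varieties whose geometric fibers are connected
of dimension one. The notation $G_s$, $d(s)$, $Z_s$ is also used for points of a
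variety mapping to $S$.

An \emph{isocrystal over $k$} is a finite dimensional $W(k)[1/p]$-vector space
with a bijective Frobenius-semilinear map $\varphi$. By Dieudonn\'e--Manin these
form a semisimple category, which does not change when $k$ is replaced by $K$.
In a Lie algebra object of this category, subalgebras and ideals are always
required to be sub-isocrystals.

For a perfect ring $A$, let $A[[v_1,\dots,v_r]]_\pf$ be the completion of
$A[v_1^{1/p^\infty},\dots,v_r^{1/p^\infty}]$ at $(v_1,\dots,v_r)$. Its elements
are series with finitely many terms below any given degree. If $x$ is a
homomorphism defined on the coefficients of a series $P$, then $P^x$ is the
series obtained by applying $x$ to them.

\begin{rmk}\label{rmk:covers}
Let $Y\to B$ be a dominant map of $k$-varieties with $\dim Y=\dim B+1$. There is
a family of curves $Y'\to B'$ with compatible dominant quasi-finite maps
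$Y'\to Y$ and $B'\to B$, possibly inseparable. We may require $Y'\to Y$ to
factor through any given dominant quasi-finite map.

Over a dense open subset of $B$, each component $C$ of a geometric fiber is
dominated by a geometric fiber $C'$ of $Y'\to B'$. The fibers of $C'\to C$, and
the complement of its image, have bounded size. The group $G(C)$, the property
of coming from $k$, and atypicality are the same for $C$ and $C'$. So in
questions of boundedness over a dense open subset of $B$, we may replace $Y\to B$
by $Y'\to B'$.
\end{rmk}

\section{Background}

\subsection{Monodromy groups}\label{sec:mono}

We use the following known results.

\begin{thm}\label{thm:known}
Let $Z$ be a smooth $k$-variety, and let $\V$ and $\E$ be the $H^i$ of a smooth
projective family over $Z$.
\begin{enumerate}[(a)]
\item \textup{(\cite{Del1}, \cite{Laz}, \cite{Pal}, \cite{DA1})} The
$F$-isocrystal $\E$ is overconvergent, and semisimple as such. Let $G^\dagger$
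be the monodromy group of the underlying overconvergent isocrystal. It becomes
connected on a finite \'etale cover of $Z$. Its identity component and $G(Z)$
are semisimple. Over a common algebraically closed field they are isomorphic,
compatibly with their tautological representations.
\item \textup{(\cite[Theorem 1.1.1]{DA2})} If the Newton polygon of $\E$ is
constant, then the monodromy group of the underlying convergent isocrystal is
the stabilizer in $G^\dagger$ of the slope filtration.
\item \textup{(\cite[Theorem II]{DvH})} Under the same hypothesis, the monodromy
group of $\E$ over the completed local ring at a closed point is the unipotent
radical of that stabilizer.
\end{enumerate}
\end{thm}

The adjoint representation of $G^\dagger$ defines
$\fg_Z\subseteq\mathscr End(\E)$. When $G^\dagger$ is connected, $\fg_Z$ is the
annihilator of the horizontal tensors of the overconvergent isocrystal. Hence
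$\fg_Z$ is stable under Frobenius. For a map $Z'\to Z$ we have
$\fg_{Z'}\subseteq\fg_Z|_{Z'}$. By (a), equality holds if and only if
$G(Z')=G(Z)$. In particular it holds if the map is dominant.

\begin{lem}\label{lem:fibers}
Let $Y\to T$ be a smooth surjective map of smooth $k$-varieties with
geometrically connected fibers. Let $\Delta\subseteq\pi_1(Y)$ be the image of
the fundamental group of the geometric generic fiber. Then $\Delta$ is normal,
$\pi_1(Y)/\Delta=\pi_1(T)$, and $\Delta$ contains the image of $\pi_1(Y_t)$ for
every geometric point $t$.

Given a $\Q_\ell$-local system on $Y$, the groups $\Delta$ and $\pi_1(Y_t)$ have
the same image in its monodromy group for all $t$ in a dense open subset of $T$.
\end{lem}

\begin{proof}
The first assertions follow from the exact sequence of \cite[Lemma 2]{KL}. The
image $\Pi$ of $\Delta$ is a compact $\ell$-adic Lie group, so its Frattini
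subgroup is open. Choose an open normal subgroup $\Gamma\subseteq\pi_1(Y)$ such
that $\Gamma\cap\Delta$ maps into the Frattini subgroup. Over a dense open subset
of $T$, the geometric fibers of the cover attached to $\Gamma$ have a constant
number of components. There $\pi_1(Y_t)$ and $\Delta$ have the same image in
$\pi_1(Y)/\Gamma$, so $\pi_1(Y_t)$ surjects onto $\Pi$.
\end{proof}

\begin{lem}\label{lem:constant}
In Setup \ref{set:main}, suppose that $G(C)=G$ and that $C$ comes from $k$. Then
$G_s=1$ for infinitely many $s\in C(K)$, and $G_s=G$ for all but finitely many
of the other points.
\end{lem}

\begin{proof}
Take $C'$, $C_0$ and $\mathscr W$ as in the definition, and shrink the curves so
that they are smooth. Spread $C'$ out to a family of curves $Y\to B$ with maps to
$S$ and $C_0$. The connected monodromy group of $\V\oplus\mathscr W$ on $Y$ lies
in $G\times G$. By Lemma \ref{lem:fibers} it contains the diagonal as a normal
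subgroup. As $G$ is semisimple, it equals the diagonal.

So $\V$ and $\mathscr W$ have the same connected monodromy group on every
subvariety of $Y$. If $s\in C'(K)$ lies over $C_0(k)$, this gives $G_s=1$.
Otherwise $Z_s$ dominates $C_0$, and $G_s=G$.
\end{proof}

\subsection{Isocrystals and formal groups}\label{sec:formal}

A \emph{test ring} is a perfect $k$-algebra $R$ which is complete for a finitely
generated ideal $I$. Let $\m_R=\sqrt I$ and
$\BB(R)=B^+_{\mathrm{cris}}(R/I)$. For an isocrystal $L$ over $k$ put
\[
  L(R)=(L\otimes\BB(R))^{\varphi=1}.
\]
This does not depend on the choice of $I$, since Frobenius identifies $R/I$ with
$R/I^{[p]}$.

Suppose that the slopes of $L$ lie in $[-1,0)$, and let $d(L)$ be the sum of
their absolute values. Then $L$ is the covariant isocrystal of a $p$-divisible
formal group $H_L$ of dimension $d(L)$. By \cite[Theorem A]{SW},
\begin{equation}\label{eq:SW}
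  L(R)=\varprojlim_{[p]}H_L(R/I)=\varprojlim_{[p]}H_L(R)=H_L(R)
  \cong\m_R^{\,d(L)} .
\end{equation}
We fix coordinates on each $H_L$. By Yoneda's lemma, a natural transformation
between such functors is given by elements of a ring
$k[[v_1,\dots,v_r]]_\pf$ without constant term. This applies to morphisms of
isocrystals, to Lie brackets, and to the Baker--Campbell--Hausdorff product.

Let $\Omega\supseteq k$ be algebraically closed, and let $O$ be the valuation
ring of a completed algebraic closure of $\Omega((t))$. For $w\in L(O)$ let
$\val(w)$ be the least valuation of a coordinate of $w$. This satisfies the
ultrametric inequality. We need two more facts.

First, if $L$ is simple of slope $-a/b$, we choose $H_L$ over $\F_p$ so that
$[p^a]$ is the $b$th power of Frobenius. Then
\begin{equation}\label{eq:rate}
  \val(p^nw)=p^{nb/a}\val(w)\qquad\text{whenever }a\mid n .
\end{equation}
Second, $\BB(O)$ is Fontaine's ring $B^+_{\mathrm{cris}}$ of an untilt, so it is
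a domain. The periods of a lift of $H_L$ to characteristic $0$ lie in $L(O)$.
Hence
\begin{equation}\label{eq:span}
  L(O)\text{ spans }L\otimes\Frac\BB(O).
\end{equation}

\subsection{Taylor expansions}\label{sec:taylor}

Let $F$ be a perfect field with a transcendence basis over a subfield $F_1$, and
single out an element $y$ of the basis. By Hensel's lemma there is a unique
homomorphism $\theta_v\colon F\to F[[v]]_\pf$ which is the identity at $v=0$,
sends $y$ to $y+v$, and fixes $F_1$ and the other basis elements. By uniqueness,
$\theta_v\theta_{v_1}=\theta_{v+v_1}$. We have $\theta_vf=f$ exactly when $f$ is
algebraic over the field generated by $F_1$ and the other basis elements.

Call $z\in F[[v]]_\pf$ \emph{regular} if, for some $a\in\Z$, it is an ordinary
power series in $v^{p^a}$ with zero constant term and nonzero linear term. A
regular series is a coordinate: $F[[z]]_\pf=F[[v]]_\pf$.

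\begin{lem}\label{lem:regular}
For $f\in F$, the series $\theta_vf-f$ is zero or regular.
\end{lem}

\begin{proof}
Some $f^{p^n}$ is separable over the field generated by $F_1$ and the basis, so
$\theta_vf\in F[[v^{1/p^n}]]$. If it is not constant, take the largest $a$ for
which it is a series in $w=v^{p^a}$. Its derivative with respect to $w$ is then
nonzero. By the identity $\theta_v\theta_{v_1}=\theta_{v+v_1}$, this derivative
is obtained by applying $\theta_v$ to the coefficient of $w$.
\end{proof}

\subsection{Parallel transport}\label{sec:transport}

\begin{setup}\label{set:local}
Let $Y\to B$ be a family of curves with $Y$ and $B$ affine, and with a map
$Y\to S$. Let $y_1,\dots,y_r$ be \'etale coordinates on $B$, and
$y_0,\dots,y_r$ \'etale coordinates on $Y$. Assume that on $Y$ the Newton polygon
of $\E$ is constant and $G^\dagger$ is connected. Assume that the geometric
generic fiber has monodromy group $G(Y)$. Let $A$ be the perfection of the
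coordinate ring of a universal profinite \'etale cover of $Y$, and let
$E=\Frac A$.
\end{setup}

The $F$-isocrystal $\E$ has a slope filtration, which splits over the perfection
of $Y$. Its graded pieces correspond to representations of $\pi_1(Y)$ (see
\cite{Kat}, \cite{Ked}). So there is an isocrystal $M$ over $k$ and a
Frobenius-equivariant isomorphism $\iota$ from $M\otimes_{W(k)} W(A)$ to the
value of $\E$ on $W(A)$. The group $\pi_1(Y)$ changes $\iota$ through a
representation $\kappa\colon\pi_1(Y)\to\Aut(M)$.

Over a connected perfect scheme, morphisms between constant $F$-isocrystals are
constant. Hence the horizontal tensors of $\E$ become tensors of $M$, and $\fg_Y$
becomes a Lie subalgebra $\fg\subseteq\End(M)$. We grade $\fg$ by slopes and put
\[
  \fu=\fg_{<0}/\fg_{<-1}.
\]
This is a nilpotent Lie algebra with $d(\fu)=d(Y)$. We write $\exp\fu(R)$ for
$\fu(R)$ with the Baker--Campbell--Hausdorff product.

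Let $R$ be a test ring and let $x,y\colon A\to R$ be $k$-homomorphisms which
agree modulo $\m_R$. For a suitable $I$ they induce the same map
$\Spec R/I\to Y$. We thus get two trivializations $\iota_x$ and $\iota_y$ of the
value of $\E$ on $\BB(R)$.

The automorphism $\iota_x^{-1}\iota_y$ commutes with $\varphi$, fixes the
horizontal tensors and preserves the slope filtration. It is the identity on the
graded pieces, because an element of $\BB(R)^{\varphi=1}$ is determined by its
reduction modulo $\m_R$. So its logarithm lies in $\fg_{<0}(R)$. Let
\[
  P(x,y)\in\exp\fu(R)
\]
be its image. This is functorial in $R$, and
\begin{equation}\label{eq:cocycle}
  P(x,y)P(y,z)=P(x,z).
\end{equation}

For $u\in\m_R^{r+1}$, let $x+u\colon A\to R$ be the unique homomorphism which
agrees with $x$ modulo $\m_R$ and sends $y_j$ to $x(y_j)+u_j$. The universal case
is $R=A[[u_0,\dots,u_r]]_\pf$. So the coordinates of $\log P(x,x+u)$ are obtained
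by applying $x$ to fixed series in $u$, which have coefficients in $A$ and no
constant term. Setting $u=(v,0,\dots,0)$ in the universal case gives the
\emph{vertical series}
\[
  P(v)\in\exp\fu(A[[v]]_\pf).
\]
Let $\theta_v$ be the Taylor expansion on $E$ which translates $y_0$ and fixes
$k(B)$. Then
\begin{equation}\label{eq:vertical}
  P(v+v_1)=P(v)\,P^{\theta_v}(v_1),\qquad
  P^\sigma(v)=\Ad(\kappa(\sigma))^{-1}P(v)\quad(\sigma\in\pi_1(Y)).
\end{equation}

\begin{lem}\label{lem:sub}
Let $x\colon A\to K$ lie over $s\in Y(K)$. There is a subalgebra
$\fl_x\subseteq\fu$ with $d(\fl_x)=d(s)$ and the following property. If
$R=K[[t]]_\pf$, and $y\colon A\to R$ reduces to $x$ and lies over an $R$-point of
$Z_s\subseteq Y$, then $\log P(x,y)\in\fl_x(R)$.
\end{lem}

\begin{proof}
Under $\iota_x$, the fiber of $\fg_{Z_s}$ at $s$ is the base change of a
subalgebra $\fh\subseteq\fg$. Let $\fl_x$ be the image of $\fh_{<0}$ in $\fu$.

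Lift $x$ and $y$ compatibly to a finite \'etale cover of $Z_s$ with connected
monodromy group. Under $\iota_x$ or $\iota_y$, a horizontal tensor on this cover
becomes a constant tensor of $M$. The two tensors agree modulo $\m_R$, so they
are equal. Thus $\iota_x^{-1}\iota_y$ fixes these tensors, and its logarithm lies
in $\fh(R)$.
\end{proof}

By a \emph{character} of $\fu$ we mean a morphism of isocrystals
$\chi\colon\fu\to L$ which kills $[\fu,\fu]$, where $L$ has slopes in $[-1,0)$.

\begin{prop}\label{prop:char}
Let $\chi$ be a nonzero character, and put $q(v)=\chi(\log P(v))$. Then
$q\neq0$. Moreover, one of the coordinates $z$ of $q$ is regular, and all the
coordinates of $q$ lie in $E[[z]]$.
\end{prop}

\begin{proof}
Let $x\colon A\to K$ be a $k$-homomorphism and put $R=K[[v]]_\pf$. Pull $\E$ back
to $K[[v]]$ along $x+(v,0,\dots,0)$. There the graded pieces of the slope
filtration are constant. Consider the isomorphisms from $M$ to $\E$ over
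$W(K)[[v]][1/p]$ which respect the horizontal tensors of $\E|_Y$, the filtration,
and the trivialization of the graded pieces. Such an isomorphism exists after the
faithfully flat extension to $W(R)[1/p]$. So they form a torsor under
$\exp\fg_{<0}$, with a connection and a Frobenius. Pushing it out along $\chi$
gives an extension of $F$-isocrystals over $K[[v]]$,
\[
  0\to L\to\mathscr M\to\mathbf 1\to0 .
\]

After multiplying its class by some $p^n$, this comes from an extension of
Dieudonn\'e crystals. By \cite[Main Theorem 1]{dJ} it comes from an extension of
$\Q_p/\Z_p$ by $H_L$, and so from a point $q_0\in H_L(K[[v]])$. Over $R$ the
extension has a unique splitting. Over $R/(v)$ it also has the splitting which
comes from $K$. Under \eqref{eq:SW} the difference of these splittings is $q_0$.
The same two splittings are given by $\iota_{x+(v,0,\dots,0)}$ and $\iota_x$.
Hence $q_0=\pm p^nq^x$.

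Taking $x$ injective, we see that the coordinates of $q$ are ordinary power
series in some $v^{1/p^j}$. Next, by Lemma \ref{lem:fibers} there is a closed
fiber of $Y\to B$ with monodromy group $G(Y)$. Take $x$ over a closed point of
that fiber. By Theorem \ref{thm:known}(c), the monodromy group of $\E$ over
$k[[v]]$ is $\exp\fg_{<0}$. So $\mathscr M$ does not split, and $q\neq0$.

Finally, take the largest $a$ such that $q$ is a series in $w=v^{p^a}$, so that
$dq/dw\neq0$. By \eqref{eq:vertical} we have
$q(v+v_1)=q(v)+q^{\theta_v}(v_1)$ in $H_L$. Differentiating with respect to
$v_1^{p^a}$ at $0$ shows that the linear term of $q$ in $w$ is nonzero. Any
coordinate with nonzero linear term will serve as $z$.
\end{proof}

\section{Proof of Theorem \ref{thm:key}}\label{sec:key}

By Remark \ref{rmk:covers} we may assume that we are in Setup \ref{set:local}.
For every geometric fiber $C$ we have $d(C)\leq d(\fu)$. So if $x$ lies over an
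atypical point, then $d(\fu/\fl_x)\geq2$.

\subsection{A formal arc through the generic point}

\begin{prop}\label{prop:arc}
There are algebraically closed fields $k\subseteq\Omega_0\subseteq\Omega$, an
injective $k$-homomorphism $x\colon A\to\Omega$, a nonzero
$\gamma=(\gamma_0,\dots,\gamma_r)\in(t\Omega[[t]])^{r+1}$, and a subalgebra
$\fl\subseteq\fu$, such that:
\begin{enumerate}[(a)]
\item $x(y_j)\in\Omega_0$ and $\gamma_j\in\Omega_0[[t]]$ for $j\geq1$, while
$x(y_0)\notin\Omega_0$;
\item $d(\fu/\fl)\geq2$ and $\log P(x,x+\gamma)\in\fl(\Omega[[t]]_\pf)$.
\end{enumerate}
\end{prop}

\begin{proof}
Enumerate the proper closed subsets of $B$. Choose
$b_n\in B(K_n)\setminus B(k)$ outside the first $n$ of them, such that the set
$\Sigma_n$ of atypical points of $Y_{b_n}$ has at least $n$ elements. One of the
coordinates of $b_n$ is transcendental over $k$. Extend it to a transcendence
basis of $K_n$, and let $\theta^{(n)}_\tau$ be the Taylor expansion which
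translates it.

By Lemma \ref{lem:regular}, after replacing the variable $\tau$ by some
$\tau^{p^a}$ with $a\in\Z$, the series
\[
  \beta_{n,j}(\tau)=\theta^{(n)}_\tau(y_j(b_n))-y_j(b_n),\qquad 1\leq j\leq r,
\]
lie in $\tau K_n[[\tau]]$, and one of them has a nonzero linear term.

For $s\in\Sigma_n$, let $e(s)\geq0$ be the least integer such that
$\theta^{(n)}_\tau(y_0(s))$ is a power series in $t=\tau^{1/p^{e(s)}}$. Let
$\gamma_s(t)$ be the tuple of the series $\theta^{(n)}_\tau(y_j(s))-y_j(s)$ for
$0\leq j\leq r$. It has a nonzero linear term. This term comes from the
$\beta_{n,j}$ if $e(s)=0$, and from the coordinate $j=0$ otherwise, by
Lemma \ref{lem:regular}. Since $\theta^{(n)}_\tau$ is a $k$-homomorphism, the arc
$s+\gamma_s$ lies in $Z_s$.

Fix a nonprincipal ultrafilter, and let $\Omega$ be the ultraproduct of the
$K_n$. Ultraproducts of power series are taken coefficientwise. The point
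$b=(b_n)$ is a generic point of $B$. Let $\Omega_0\subseteq\Omega$ be the
algebraic closure of the field generated over $k$ by $b$ and the coefficients of
the series $\beta_j=(\beta_{n,j})_n$. This field is countable.

The ultraproduct of the $\Sigma_n$ is uncountable, and $y_0$ is finite-to-one on
it. So there are $s_n\in\Sigma_n$ with $(y_0(s_n))_n\notin\Omega_0$. Choose
$x_n\colon A\to K_n$ over $s_n$, and let $x$ and $\gamma$ be the ultraproducts of
the $x_n$ and the $\gamma_{s_n}$. The $x(y_j)$ are algebraically independent over
$k$, so $x$ is injective. The linear term of $\gamma$ is nonzero. If $e(s_n)$ is
equal to a constant $e$ along the ultrafilter, then $\gamma_j=\beta_j(t^{p^e})$
for $j\geq1$. Otherwise $\gamma_j=0$ for $j\geq1$. This proves (a).

The sub-isocrystals of $\fu$ are parametrized by a finite union of products of
Grassmannians over $p$-adic division algebras, which is a compact space. Let
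$\fl$ be the limit of the $\fl_{x_n}$ along the ultrafilter. It is a subalgebra
with $d(\fu/\fl)\geq2$. Choose idempotent endomorphisms $\pi_n$ and $\pi$ of the
isocrystal $\fu$, with kernels $\fl_{x_n}$ and $\fl$, such that $\pi_n\to\pi$.

Put $w_n=\log P(x_n,x_n+\gamma_{s_n})$ and $w=\log P(x,x+\gamma)$. These come
from one universal series, so the $t$-adic orders of the $w_n$ have a positive
lower bound. By Lemma \ref{lem:sub} we have $\pi(w_n)=(\pi-\pi_n)(w_n)$. Since
$\pi-\pi_n$ is divisible by higher and higher powers of $p$ in $\End(H_\fu)$, the
order of $\pi(w_n)$ tends to infinity along the ultrafilter.

Each coefficient of $\pi(w)$ is a fixed polynomial in finitely many elements of
$x(A)$ and $p$-power roots of coefficients of $\gamma$. It is therefore the
ultraproduct of the corresponding coefficients of the $\pi(w_n)$. So $\pi(w)=0$,
which proves (b).
\end{proof}

We fix these data for the rest of the section. Let $\theta_v$ also denote a
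Taylor expansion on $\Omega$ which fixes $\Omega_0$ and translates $x(y_0)$.
Applied to coefficients, it maps $\Omega[[t]]_\pf$ to $R=\Omega[[t,v]]_\pf$.
Consider the four $R$-points
\[
  x,\qquad x'=x+\gamma,\qquad y=\theta_v\circ x,\qquad y'=\theta_v\circ x'.
\]
By Proposition \ref{prop:arc}(a), we have $y=x+(v,0,\dots,0)$ and
$y'=x'+(v',0,\dots,0)$ for some $v'\in\m_R$. Put $l=P(x,x')$ and
$l'=P(y,y')=\theta_v(l)$. Both lie in $\exp\fl(R)$. By \eqref{eq:cocycle},
\begin{equation}\label{eq:square}
  l\cdot P^{x'}(v')=P^x(v)\cdot l' .
\end{equation}
Since $x$ is injective, all four points extend to $E$.

\subsection{Passing to an ideal}\label{sec:normal}

\begin{prop}\label{prop:ideal}
There is an ideal $\fn\subseteq\fu$ with $d(\fu/\fn)\geq2$ such that
$l,l'\in\exp\fn(R)$.
\end{prop}

\begin{proof}
Let $\fn_1$ be the ideal generated by $\fl$. It is proper, because $\fu$ is
nilpotent. If $d(\fu/\fn_1)\geq2$ we are done. So assume that $L=\fu/\fn_1$ has
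$d(L)=1$. Then $L$ is a simple isocrystal of some slope $-1/h$, and it is abelian
as a Lie algebra.

Let $q$ be the series attached to the character $\fu\to L$. It is regular by
Proposition \ref{prop:char}. By \eqref{eq:square} we have $q^{x'}(v')=q^x(v)$.
It follows that $v'$ is a unit multiple of $v$ in $R$.

The Lie algebra $L$ acts on $\fa=\fn_1/[\fn_1,\fn_1]$. Since $\fl$ is a proper
subalgebra of the nilpotent algebra $\fn_1$, it does not surject onto $\fa$.
Choose a surjection $\psi\colon\fa\to L'$ which kills the image of $\fl$, with
$L'$ simple of slope $-\lambda$. Let $O$ be as in Section \ref{sec:formal}, and
let $\xi\in\fa(O)$ be the image of $\log l$. We claim that
\begin{equation}\label{eq:claim}
  \psi(w^j\xi)=0\qquad\text{for all }w\in L(O)\text{ and }j\geq0 .
\end{equation}

We may assume that $w\neq0$. The map $q^x\colon\m_O\to L(O)$ is bijective, so we
may define $v_n\in\m_O$ by $q^x(v_n)=p^nw$. By \eqref{eq:rate}, $\val(v_n)$ is a
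positive constant times $p^{hn}$. Specialize \eqref{eq:square} along the map
$R\to O$ which sends $t$ to $t$ and $v$ to $v_n$. Let $a_n$, $a_n'$ and $l_n'$ be
the images of $P^x(v)$, $P^{x'}(v')$ and $l'$. Then
\[
  (a_n^{-1}la_n)(a_n^{-1}a_n')=l_n' ,
\]
and both factors on the left lie in $\exp\fn_1(O)$. On this group
$\psi\circ\log$ is a homomorphism, and it kills $l_n'$. Therefore
\begin{equation}\label{eq:compare}
  \sum_{j\geq0}p^{nj}c_j=-\psi(\log(a_n^{-1}a_n')),
  \qquad c_j=\frac{(-1)^j}{j!}\psi(w^j\xi).
\end{equation}

Both $v$ and $v'$ specialize to elements of valuation $\val(v_n)$. The right side
of \eqref{eq:compare} is obtained from them by fixed series without constant
term. So its valuation is at least $cp^{hn}$, for some $c>0$ independent of $n$.

On the left, $c_0=0$. Suppose that some $c_j$ is nonzero, and take the least such
$j$. All slopes of $L^{\otimes j}\otimes\fa$ are less than $-j/h$, so
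$\lambda>j/h$. By \eqref{eq:rate}, for large $n$ divisible by the numerator of
$\lambda$, the left side has valuation exactly $p^{nj/\lambda}\val(c_j)$. Since
$j/\lambda<h$, this is eventually less than $cp^{hn}$. This contradiction proves
\eqref{eq:claim}.

By polarization, $\psi(w_1\cdots w_j\xi)=0$ for all $w_1,\dots,w_j\in L(O)$. By
\eqref{eq:span} the same holds for all $w_1,\dots,w_j\in L$. Thus
$\xi\in\fa'(O)$, where $\fa'$ is the largest $L$-submodule of $\fa$ contained in
$\ker\psi$. This is a proper sub-isocrystal of $\fa$.

Its preimage $\fn\subsetneq\fn_1$ is an ideal of $\fu$, and $d(\fu/\fn)\geq2$.
The map $\Omega[[t]]_\pf\to O$ is injective, so
$\log l\in\fn(\Omega[[t]]_\pf)$. Applying $\theta_v$ gives the assertion for
$l'$.
\end{proof}

\subsection{Algebraic first integrals}

Extend $x$ to an algebraic closure $\ov E$ of $E$. Then $x'$ has a unique
extension $\ov E\to\Omega[[t]]_\pf$ which reduces to $x$. Put
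\[
  E_0=\{c\in\ov E: x'(c)=x(c)\}.
\]
This subfield is algebraically closed, because an element of $\Omega[[t]]_\pf$
which is algebraic over $\Omega$ is constant. It is not all of $\ov E$, because
$\gamma\neq0$.

Let $\fq=\fu/\fn$ and $\fq^\ab=\fq/[\fq,\fq]$. Let $\chi\colon\fu\to\fq^\ab$ be
the projection, and let $q$ and $z$ be as in Proposition \ref{prop:char}. Write
$\ov P$ for the image of the vertical series in $\exp\fq$. Then
\eqref{eq:square} becomes
\begin{equation}\label{eq:equal}
  \ov P^{\,x'}(v')=\ov P^{\,x}(v).
\end{equation}

\begin{prop}\label{prop:integral}
There is an $f\in E\cap E_0$ which is transcendental over $k(B)$.
\end{prop}

\begin{proof}
Since $z$ is regular, we can write $\ov P(v)=\Psi(z(v))$, where $\Psi$ has
coefficients in $E$. By \eqref{eq:equal} we have $z^{x'}(v')=z^x(v)$. Call this
element $\zeta$. Then $\Psi^{x'}(\zeta)=\Psi^x(\zeta)$. As
$R=\Omega[[t,\zeta]]_\pf$, all coefficients of $\Psi$ lie in $E_0$.

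Suppose that they are all algebraic over $k(B)$. Then they are fixed by
$\theta_v$. Put $z_1=z(v)$ and $z_2=z^{\theta_v}(v_1)$, so that
$E[[v,v_1]]_\pf=E[[z_1,z_2]]_\pf$. By \eqref{eq:vertical},
\[
  \Psi(z_1)\Psi(z_2)=\Psi(z(v+v_1)).
\]
The series $\chi(\log\Psi)$ is an ordinary power series, and one of its
coordinates is the variable itself. Applying $\chi$ and taking that coordinate
shows that $z(v+v_1)=\mu(z_1,z_2)$ for a symmetric power series $\mu$. This has
two consequences.

First, $\chi(\log\Psi)$ parametrizes a smooth one-dimensional formal subgroup of
$H_{\fq^\ab}$ over $\ov E$. This subgroup is $p$-divisible, since $[p]$ is finite
on $H_{\fq^\ab}$. The quotient by it corresponds to a quotient isocrystal $L''$
of $\fq^\ab$ with $d(L'')=d(\fq^\ab)-1$. The image of $q$ in $L''$ is zero, so
$L''=0$ by Proposition \ref{prop:char}. Thus $d(\fq^\ab)=1$, and
$\chi(\log\Psi^x)$ maps $\m_O$ onto $\fq^\ab(O)$.

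Second, $\Psi(z_1)$ and $\Psi(z_2)$ commute. So the bracket
\[
  \fq^\ab\otimes\fq^\ab\to[\fq,\fq]/[\fq,[\fq,\fq]]
\]
vanishes on $O$-points. By \eqref{eq:span} it vanishes identically. As $\fq$ is
nilpotent, it is abelian. Then $d(\fq)=1$, contrary to
Proposition \ref{prop:ideal}.
\end{proof}

\begin{prop}\label{prop:fixed}
If $\sigma$ is an automorphism of $\ov E$ which fixes $k(Y)$ and $E_0$
pointwise, then $\chi\circ\Ad(\kappa(\sigma))=\chi$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:regular}, the series $\phi(v)=\theta_vf-f$ is regular. So we
can write $q(v)=\Psi_1(\phi(v))$, where $\Psi_1$ has coefficients in $E$. From
$x'(f)=x(f)$ we get $y'(f)=y(f)$, and hence
\[
  \phi^{x'}(v')=y'(f)-x'(f)=y(f)-x(f)=\phi^x(v).
\]
As in the previous proof, \eqref{eq:equal} now shows that the coefficients of
$\Psi_1$ lie in $E_0$. They are therefore fixed by $\sigma$.

The automorphism $\sigma$ also fixes $f$ and commutes with $\theta_v$, so it
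fixes the coefficients of $\phi$. Thus $q^\sigma=q$. By \eqref{eq:vertical}, the
character $\chi\circ\Ad(\kappa(\sigma))^{-1}-\chi$ kills $\log P(v)$. It is zero
by Proposition \ref{prop:char}.
\end{proof}

\subsection{Construction of the fibration}

\begin{proof}[Proof of Theorem \ref{thm:key}]
Let $F_0=E_0\cap\ov{k(B)}$. We first show that $E_0$ is algebraic over $F_0(f)$.
Let $c\in E_0$. Let $Q$ be an irreducible polynomial over $\ov{k(B)}$ with
$Q(f,c)=0$, scaled so that one coefficient is $1$.

By Proposition \ref{prop:arc}(a) we have $Q^{x'}=\sum_jt^jQ_j$, where the $Q_j$
are polynomials over $\Omega_0$. Each $Q_j$ vanishes at $(x(f),x(c))$. Also
$x(f)$ is transcendental over $\Omega_0$, because $y_0$ is algebraic over
$k(B)(f)$. So each $Q_j$ is divisible by the irreducible polynomial $Q^x$, and by
degrees it is a scalar multiple of $Q^x$. Our scaling forces $Q_j=0$ for $j>0$.
Hence $Q$ has coefficients in $F_0$, as required.

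Since $E_0\neq\ov E$, the transcendence degree of $F_0$ over $k$ is less than
$\dim B$. Choose varieties $B''$ and $T$ whose function fields have algebraic
closures $F_0$ and $E_0$, with $k(B'')(f)\subseteq k(T)$. Choose $B'$ and $Y'$
with function fields $k(B)k(B'')$ and $k(Y)k(T)$. After a finite extension of
$k(T)$, the extension $k(Y')/k(T)$ is regular. Shrinking the four varieties gives
(a), (b) and the first sentence of (c).

By Lemma \ref{lem:fibers}, the connected monodromy group of the geometric generic
fiber of $Y'\to T$ is normal in $G(Y)$. Suppose that it equals $G(Y)$. By the
same lemma there is a closed fiber $\Phi$ with $G(\Phi)=G(Y)$, and the image of
$\pi_1(\Phi)$ in $\pi_1(Y)$ consists of elements induced by automorphisms as in
Proposition \ref{prop:fixed}. So $\chi$ is invariant under $\pi_1(\Phi)$.

For some $\lambda<0$, the character $\chi$ therefore gives a nonzero map from the
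slope $\lambda$ graded piece of $\fg_\Phi$ to a constant $F$-isocrystal. By
Theorem \ref{thm:known}(b), the convergent monodromy group on $\Phi$ has Lie
algebra $\fg_{\leq0}$. As $\fg$ is semisimple, its grading is given by an element
of $\fg_0$. This element acts on $\fg_\lambda$ by the nonzero scalar $\lambda$,
so $\fg_\lambda$ has no nonzero trivial quotient. This contradiction proves (c).
\end{proof}

\section{Reductions}\label{sec:red}

\subsection{Proof of Theorem \ref{thm:main}}

Call a curve $C\to S$ \emph{admissible} if $G(C)=G$ and $C$ does not come from
$k$. Curves of degree at most $m$ form a bounded family, so it is enough to prove
the following.

\begin{prop}
Suppose that $G$ is almost simple. Let $Y\to B$ and $Y\to S$ be morphisms of
$k$-schemes of finite type. There is an $N$ such that every admissible curve
which is an irreducible component of a geometric fiber of $Y\to B$ has at most
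$N$ atypical points.
\end{prop}

\begin{proof}
We argue by induction on $\dim B$. A curve in a fiber over $B(k)$ comes from $k$,
so there is nothing to prove if $\dim B=0$. In general, the induction hypothesis
lets us replace $B$ by any dense open subset. By Remark \ref{rmk:covers} we may
then assume that $Y\to B$ is a family of curves.

We may also assume that some fiber is admissible. By Lemma \ref{lem:fibers}, the
geometric generic fiber then has monodromy group $G=G(Y)$. If the required bound
exists over some dense open subset of $B$, we are done. Otherwise
Theorem \ref{thm:key} applies, and by Remark \ref{rmk:covers} it suffices to
treat $Y'\to B'$.

Since $G$ is almost simple, $\V$ has finite monodromy on the geometric generic
fiber of $Y'\to T$. Pass to a finite \'etale cover of $Y'$ on which the image of
the fundamental group is torsion free. Then replace $T$ by a quasi-finite cover
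and shrink, so that the fibers are again geometrically connected. Now the
monodromy on the geometric generic fiber is trivial. By Lemma \ref{lem:fibers},
$\V|_{Y'}$ is the pullback of a local system on $T$.

We claim that $d(s)=d(s')$ whenever $s,s'\in Y'(K)$ have the same image in
$T(K)$. Let $Z$ be the smooth locus of the closure of $(s,s')$ in
$Y'\times_TY'$. The two pullbacks of $\V$ to $Z$ are isomorphic. So the monodromy
group of their direct sum has the same dimension as that of either summand. Apply
Theorem \ref{thm:known}(a) to the disjoint union of the two families over $Z$. It
shows that the crystalline Lie algebra of the sum maps isomorphically onto that
of each summand. These are maps of $F$-isocrystals, so the claim follows.

Shrink $T$ so that the fibers of $T\to B''$ have pure dimension one, and so that
there is a subvariety $Y_1\subseteq Y'$ which is finite, flat and surjective over
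$T$. Since $\dim B''<\dim B$, the proposition holds for $Y_1\to B''$ with some
bound $N_1$.

Let $C$ be an admissible component of a geometric fiber of $Y'\to B'$. It
dominates a component $D$ of a geometric fiber of $T\to B''$. By
Theorem \ref{thm:key}(a), the fibers of $C\to D$ have at most $N_2$ points, for a
constant $N_2$. Let $C_1$ be a component of the preimage of $D$ in $Y_{1,K}$. It
surjects onto $D$. It is admissible, because $\V$ is pulled back from $D$ on both
$C$ and $C_1$.

By the claim, $d(C_1)=d(C)$, and every atypical point of $C$ has the same image
in $D$ as some atypical point of $C_1$. So $C$ has at most $N_1N_2$ atypical
points.
\end{proof}

\subsection{Proof of Corollary \ref{cor:NS}}

There are finitely many Newton strata in $S$. By B\'ezout's theorem, the number
of points of $C$ at which the Newton polygon differs from the generic one on $C$
is bounded in terms of $m$. Let $s$ be any other point, and suppose that
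$\rho(X_s)>\rho(X_{\ov\eta})$. By Theorem \ref{thm:main} it suffices to show that
$s$ is atypical.

For this we may pass to a finite \'etale cover of $S$ on which $G^\dagger$ is
connected. Then $\E=\E'\oplus\E''$, where $\E'$ is constant and $\E''$
corresponds to $V$. Morrow's variational Tate theorem \cite[Theorem 1.4]{Mor}
says that a rational divisor class on $X_s$ whose crystalline class extends to a
horizontal section is, in cohomology, the restriction of a rational divisor class
on $X_K$. As the Picard number jumps at $s$, some line bundle on $X_s$ therefore
has a Chern class with nonzero component $\beta\in\E''_s$. We have
$\varphi\beta=p\beta$.

The line bundle spreads out over a smooth variety dominating $Z_s$. So the fiber
$\fh$ of $\fg_{Z_s}$ at $s$ kills $\beta$. Evaluation at $\beta$ gives a morphism
of isocrystals
\[
  \mathfrak{so}(\E''_s)/\fh\longrightarrow\E''_s(1)
\]
with image $\beta^\perp$. The cokernel has slope $0$, so the image contains the
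part of $\E''_s(1)$ of negative slope. Those slopes lie in $[-1,0)$, and their
absolute values add up to $\delta(C)$.

By our choice of $s$, and since $G(C)=G$, the slopes of $\mathfrak{so}(\E''_s)$
are the ones which define $d(C)$. Hence $d(C)-d(s)\geq\delta(C)\geq2$.\qed

\subsection{Proof of Theorem \ref{thm:pencil}}\label{sec:pencil}

Let $S$ be the variety of smooth surfaces of degree $e$ in $\PP^3_k$. Let $V$ be
the primitive part of $H^2$, and let $C\subseteq S_K$ be the set of smooth members
of the pencil. It is a curve of degree one, and
$\delta(C)=\binom{e-1}{3}\geq4$. We check the other hypotheses of
Corollary \ref{cor:NS}.

By \cite[Th\'eor\`eme 4.4.1]{Del1}, the monodromy of the pencil is either finite
or open in $\mathrm O(V)$. Suppose that it is finite. Specialize to a Lefschetz
pencil over a finite field with an ordinary member. By Lemma \ref{lem:fibers},
its geometric monodromy is again finite. The vanishing cycles form a single orbit
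up to sign, so they form a finite set. This set spans $V(1)$ and is permuted by
Frobenius elements. So all slopes of $V$ at all closed points are equal to $1$,
which is impossible at an ordinary member. Thus $G(C)=G=\SO(V)$. In particular
$\rho(X_{\ov\eta})=1$.

It remains to show that $C$ does not come from $k$. If it did, then by
Lemma \ref{lem:constant} infinitely many ordinary members would have $G_s=1$. We
show that every such member has its moduli point defined over $k$. The closure of
the image of $C$ would then be defined over $k$, contrary to hypothesis.

The moduli stack of smooth surfaces of degree $e$ is a Deligne--Mumford stack.
Lift the moduli point of $X_s$ to an \'etale chart. Let $Z$ be a smooth dense open
subset of its closure over $k$, with ordinary fibers. By
Theorem \ref{thm:known}(a), $\E$ is constant on a finite \'etale cover of $Z$.

Complete $Z$ at a closed point. The part of $H^2_{\mathrm{cris}}$ of slope at most
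$1$ is the Dieudonn\'e crystal of an ordinary $p$-divisible group, which is
constant up to isogeny. Its Serre--Tate parameters $q_{ab}$ are therefore
$p$-power roots of unity in a domain of characteristic $p$, so they equal $1$.
The Kodaira--Spencer map $T_Z\otimes H^1(\Omega^1)\to H^2(\OO)$ is given by the
forms $d\log q_{ab}$ \cite{Del2}, so it vanishes. By duality, so does the map
\[
  T_Z\otimes H^0(\Omega^2)\to H^1(\Omega^1).
\]

Let $J$ be the Jacobian ring of the surface at this closed point. Then
$T_Z\subseteq J_e$, and the last map is induced by multiplication
$J_e\otimes J_{e-4}\to J_{2e-4}\subseteq H^1(\Omega^1)$. Since $p\nmid e$, the ring
$J$ is an Artinian complete intersection with socle in degree $4e-8$. By
Macaulay duality, no nonzero element of $J_e$ kills $J_{e-4}$. So $T_Z=0$, and $Z$
is a point.\qed

\subsection{Proof of Corollary \ref{cor:AV}}

Let $s$ be an ordinary point with $G_s=1$. As in Section \ref{sec:pencil}, the
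Serre--Tate parameters are equal to $1$ along $Z_s$, so $s\in S(k)$. Since $C$ is
not defined over $k$, Lemma \ref{lem:constant} shows that it does not come from
$k$. The number of non-ordinary points of $C$ is bounded in terms of $m$. By
Theorem \ref{thm:main}, it remains to show that an ordinary point $s$ which is
not atypical has $G_s=\Sp_{2g}$.

At such a point the slope grading is
$\fg=\fg_{-1}\oplus\mathfrak{gl}_g\oplus\fg_1$, where $\fg_{-1}$ is the symmetric
square of the standard representation of $\mathfrak{gl}_g$ and $\fg_1$ is its
dual. The fiber $\fh$ of $\fg_{Z_s}$ is a graded semisimple subalgebra, and
$\fh_{-1}$ has codimension at most one in $\fg_{-1}$. The trace form is
nondegenerate on $\fh$. So $\fg=\fh\oplus\fh^\perp$, where $\fh^\perp$ is graded
and stable under $\fh$, and $\dim\fh^\perp_{-1}\leq1$.

If $b\in\fh^\perp_0$, then $[b,\fh_{-1}]\subseteq\fh^\perp_{-1}$. So $b$ acts on
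$\fg_{-1}$ with rank at most $2$. On the other hand, a nonzero
$b\in\mathfrak{gl}_g$ acts on the symmetric square with rank at least $g$. This
is clear for scalars. Otherwise choose a basis $e_1,\dots,e_g$ with $be_1=e_2$;
then the images of $e_1e_1,\dots,e_1e_g$ are linearly independent.

As $g\geq3$, we conclude that $\fh^\perp_0=0$, so $\fh\supseteq\mathfrak{gl}_g$.
The $\mathfrak{gl}_g$-modules $\fg_{\pm1}$ are irreducible, and $\fh_{\pm1}\neq0$.
Hence $\fh=\fg$.\qed

\begin{thebibliography}{BCFN}

\bibitem[Amb]{Amb} E. Ambrosi, \emph{Specialization of N\'eron--Severi groups in
positive characteristic}, arXiv:1810.06481.

\bibitem[And]{And} Y. Andr\'e, \emph{Pour une th\'eorie inconditionnelle des
motifs}, Publ. Math. IH\'ES \textbf{83} (1996).

\bibitem[AS]{Green} \emph{From Ax--Schanuel to green fields in positive
characteristic}, arXiv:2612.38613.

\bibitem[BKU1]{BKU1} G. Baldi, B. Klingler and E. Ullmo, \emph{On the
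distribution of the Hodge locus}, Invent. Math. \textbf{235} (2024).

\bibitem[BKU2]{BKU2} G. Baldi, B. Klingler and E. Ullmo, \emph{Non-density of the
exceptional components of the Noether--Lefschetz locus}, arXiv:2312.11246.

\bibitem[BCFN]{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag and J. Nagloo,
\emph{A differential approach to Ax--Schanuel, I}, preprint, 2021.

\bibitem[BV]{BV} A. Buium and J. F. Voloch, \emph{Lang's conjecture in
characteristic $p$: an explicit bound}, Compositio Math. \textbf{103} (1996).

\bibitem[Cha]{Cha} C.-L. Chai, \emph{A rigidity result for $p$-divisible formal
groups}, Asian J. Math. \textbf{12} (2008).

\bibitem[Chr]{Chr} A. Christensen, \emph{Specialization of N\'eron--Severi groups
in characteristic $p$}, arXiv:1810.06550.

\bibitem[DA1]{DA1} M. D'Addezio, \emph{The monodromy groups of lisse sheaves and
overconvergent $F$-isocrystals}, Selecta Math. \textbf{26} (2020).

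\bibitem[DA2]{DA2} M. D'Addezio, \emph{Parabolicity conjecture of
$F$-isocrystals}, Ann. of Math. \textbf{198} (2023).

\bibitem[DvH]{DvH} M. D'Addezio and P. van Hoften, \emph{Hecke orbits on Shimura
varieties of Hodge type}, arXiv:2205.10344.

\bibitem[dJ]{dJ} A. J. de Jong, \emph{Crystalline Dieudonn\'e module theory via
formal and rigid geometry}, Publ. Math. IH\'ES \textbf{82} (1995).

\bibitem[Del1]{Del1} P. Deligne, \emph{La conjecture de Weil. II}, Publ. Math.
IH\'ES \textbf{52} (1980).

\bibitem[Del2]{Del2} P. Deligne, \emph{Cristaux ordinaires et coordonn\'ees
canoniques}, in Surfaces alg\'ebriques, Lecture Notes in Math. \textbf{868},
Springer, 1981.

\bibitem[Ill]{Ill} L. Illusie, \emph{Ordinarit\'e des intersections compl\`etes
g\'en\'erales}, in The Grothendieck Festschrift II, Birkh\"auser, 1990.

\bibitem[Jia]{Jia} R. Jiang, \emph{$p$-adic monodromy and mod $p$ unlikely
intersections, I and II}, arXiv:2308.06854 and arXiv:2512.00687.

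\bibitem[JSY]{JSY} R. Jiang, A. N. Shankar and Z. Yang, \emph{Picard rank jumps
for families of K3 surfaces in positive characteristic}, arXiv:2603.22678.

\bibitem[Kat]{Kat} N. Katz, \emph{Slope filtration of $F$-crystals},
Ast\'erisque \textbf{63} (1979).

\bibitem[KL]{KL} N. Katz and S. Lang, \emph{Finiteness theorems in geometric
classfield theory}, Enseign. Math. \textbf{27} (1981).

\bibitem[Ked]{Ked} K. Kedlaya, \emph{Notes on isocrystals}, J. Number Theory
\textbf{237} (2022).

\bibitem[KT]{KT} B. Klingler and S. Tayou, \emph{The Zilber--Pink conjecture for
varieties not defined over $\ov\Q$}, arXiv:2504.00865.

\bibitem[LS]{LS} Y. H. J. Lam and A. N. Shankar, \emph{A characteristic $p$
analogue of the Andr\'e--Pink--Zannier conjecture}, arXiv:2505.12521.

\bibitem[Laz]{Laz} C. Lazda, \emph{Incarnations of Berthelot's conjecture},
J. Number Theory \textbf{166} (2016).

\bibitem[MP]{MP} D. Maulik and B. Poonen, \emph{N\'eron--Severi groups under
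specialization}, Duke Math. J. \textbf{161} (2012).

\bibitem[Mor]{Mor} M. Morrow, \emph{A variational Tate conjecture in crystalline
cohomology}, J. Eur. Math. Soc. \textbf{21} (2019).

\bibitem[P\'al]{Pal} A. P\'al, \emph{The $p$-adic monodromy group of abelian
varieties over global function fields of characteristic $p$}, Doc. Math.
\textbf{27} (2022).

\bibitem[PS]{PS} J. Pila and T. Scanlon, \emph{Effective transcendental
Zilber--Pink for variations of Hodge structures}, preprint, 2021.

\bibitem[SW]{SW} P. Scholze and J. Weinstein, \emph{Moduli of $p$-divisible
groups}, Camb. J. Math. \textbf{1} (2013).

\end{thebibliography}
\end{document}
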